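\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The minimum number of edge-disjoint triangles\\ at every edge density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
He and Ma found the best linear lower bound on the fractional clique packing number of a $K_{M+1}$-free graph in terms of its number of edges. For triangles, we replace their bound by the exact extremal curve, for every $M\ge5$ and every edge density. The curve lies strictly above their line except at its two endpoints. The result includes graphs with no forbidden clique, so it determines, up to $o(n^2)$, how many edge-disjoint triangles a graph with $n$ vertices and a given number of edges must contain.
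\end{abstract}

\section{Introduction}

Let $\nu_3(G)$ be the maximum number of edge-disjoint triangles in $G$, and let $\nu_3^*(G)$ be its fractional relaxation. A \emph{cover} assigns nonnegative weights to the edges so that every triangle has weight at least $1$. By duality, $\nu_3^*(G)$ is the minimum total weight of a cover. The problem of minimizing $\nu_3$ among graphs with $n$ vertices and $n^2/4+k$ edges goes back to Erd\H{o}s~\cite{Er}.

\paragraph{Previous results.}
For arbitrary graphs, Kr\'al', Lidick\'y, Martins and Pehova~\cite{KLMP} proved $\nu_3\ge 2k/3-o(n^2)$. Blumenthal et al.~\cite{BLP} reduced the error to $O(1)$, and Balogh and Wigal~\cite{BW} extended the asymptotic bound to larger cliques. Sharpening work of Gy\H{o}ri~\cite{Gy}, Bai, He, Ma and Yan~\cite{BHMY} showed that the minimum is $k-(4/9+o(1))k^2/n^2$ when $n\ll k\ll n^2$. Both \cite{BW} and \cite{BHMY} leave the intermediate densities open.

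Gy\H{o}ri and Keszegh~\cite{GK} proved $\nu_3\ge k$ for $K_4$-free graphs. He and Ma~\cite{HM} found the best linear bound for fractional $K_r$-packings in $K_{M+1}$-free graphs. For triangles and $M\ge4$ it reads
\begin{equation}\label{eq:HM}
\nu_3^*(G)\ge\frac{2(M-1)}{3(M-2)}\Bigl(e(G)-\frac{n^2}4\Bigr).
\end{equation}
They report that a companion paper determines the whole triangle density curve for $M=3,4$, and that the problem is open for larger forbidden cliques. We solve it for all remaining $M$. We do not treat $K_r$-packings with $r\ge4$.

\paragraph{New results.}
Let $5\le M\le\infty$, where $M=\infty$ means that no clique is forbidden and $1/\infty=0$. Put
\[
m=M-1,\quad q=M-2,\quad e_M=\tfrac12\bigl(1-\tfrac1M\bigr),\quad
\Delta(t)=1+t^2-\tfrac{2t}m,\quad \Gamma(t)=4-6t+t^2-\tfrac{2t}q,
\]
and define
\[
S_M(t)=\begin{cases}
(1-t)^2/\Delta(t),&1/m\le t\le1/2,\\
(2-3t)^2/\Gamma(t),&1/2<t\le2/3,\ M\ge6,\\
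(2-3t)/2,&1/2<t\le2/3,\ M=5,
\end{cases}
\qquad
f_M(e)=\min_{\frac1m\le t\le\frac23}\frac{4e-1+S_M(t)}{12(1-t)}.
\]
The minimum exists because $S_M$ is lower semicontinuous. Let $t_M(n)$ be the number of edges of the $M$-partite Tur\'an graph, with $t_\infty(n)=\binom n2$.

\begin{theorem}\label{thm:main}
Let $5\le M\le\infty$.
\begin{enumerate}
\item[(a)] Every $K_{M+1}$-free graph $G$ on $n\ge1$ vertices satisfies
\[
\nu_3^*(G)\ge f_M\bigl(e(G)/n^2\bigr)\,n^2 .
\]
\item[(b)] For every integer $E$ with $n^2/4\le E\le t_M(n)$, some $M$-colorable graph with $n$ vertices and $E$ edges has $\nu_3^*\le f_M(E/n^2)n^2+O_M(n)$.
\item[(c)] The bound in (a) is strictly larger than \eqref{eq:HM} whenever $1/4<e(G)/n^2<e_M$. For $M=\infty$, the coefficient in \eqref{eq:HM} is read as $2/3$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For $n^2/4\le E\le\binom n2$, the minimum of $\nu_3$ over graphs with $n$ vertices and $E$ edges is $f_\infty(E/n^2)n^2+o(n^2)$. If $F$ is a fixed graph with $\chi(F)=M+1\ge6$ and $n^2/4\le E\le t_M(n)$, then the minimum over $F$-free graphs is $f_M(E/n^2)n^2+o(n^2)$.
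\end{corollary}

\begin{proof}
Haxell and R\"odl~\cite{HR} proved that $\nu_3^*-\nu_3=o(n^2)$ uniformly over $n$-vertex graphs. Erd\H{o}s, Frankl and R\"odl~\cite{EFR} proved that an $F$-free graph can be made $K_{\chi(F)}$-free by deleting $o(n^2)$ edges. Since $f_M$ is $1$-Lipschitz and $M$-colorable graphs are $F$-free, Theorem~\ref{thm:main} gives both statements.
\end{proof}

Expanding at $t=2/3$ gives $f_\infty(1/4+z)=z-\frac49z^2+O(z^3)$, in agreement with~\cite{BHMY}.

\paragraph{Method.}
The function $f_M$ is concave and \eqref{eq:HM} is its chord, so symmetrization with a linear objective, as in \cite{BW,HM}, cannot give more than \eqref{eq:HM}. We instead vary a weighted counterexample, in the spirit of Razborov~\cite{Ra}. We use F\"uredi and Maleki's reduction to independence number two~\cite{FM} and, like~\cite{HM}, a second-order optimality condition. Here the resulting quadratic form has exactly one positive direction. This forces all non-edges of the counterexample to meet two special vertices, and we then exclude such graphs directly.

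\section{The constructions}\label{sec:con}

Write $S=S_M$ and $f=f_M$. To a pair of reals $(e,\nu)$ we associate $\omega=e-3\nu$, $\rho=1-2e$ and the \emph{line}
\begin{equation}\label{eq:line}
\sigma_{e,\nu}(\tau)=1-4e+12(1-\tau)\nu=1-4(1-\tau)\omega-2\tau(1-\rho).
\end{equation}
The line determines the pair. We have $\nu<f(e)$ if and only if $\sigma_{e,\nu}<S$ on $[1/m,2/3]$. The line of $(e,f(e))$ lies below $S$ and touches it at the minimizers in the definition of $f(e)$. We call these points \emph{active} for $e$. We shall often use
\begin{equation}\label{eq:third}
\rho-4\omega=\frac{3\sigma_{e,\nu}(1/3)-1}2,\qquad
\alpha:=S(1/3)=\frac{2m}{5m-3}=0.4+\frac{0.24}{q+0.4}.
\end{equation}

Both constructions have vertex classes $K,B,C$ of relative sizes $a,b,c$. The sets $B$ and $C$ are independent, and $B$ is completely joined to $K\cup C$. We write $e$ and $\nu$ for the number of edges and the weight of the given cover, divided by $n^2$, in the limit of large $n$. For $M=\infty$ the set $K$ is a clique. In that case Type~I appears in \cite{Gy,BHMY} and Type~II in \cite{FM,BW}.

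\paragraph{Type I ($M\ge6$, $1/2<t<2/3$).}
The set $K$ spans a balanced complete $q$-partite graph and is completely joined to $C$. Give weight $0$ to the $BC$ edges, $2/3$ to the $KC$ edges and $1/3$ to all others. Then $\rho=b^2+c^2+a^2/q$ and $\omega=c(b-a)$. Take
\[
a=\frac{2-3t}{\Gamma(t)}\le\frac12,\qquad b=\frac{1-at}2,\qquad c=\frac{1-a(2-t)}2 .
\]
By substitution, the line is
\begin{equation}\label{eq:lineI}
2a(2-3\tau)-a^2\Gamma(\tau)+a^2(\tau-t)^2 .
\end{equation}
On this range $S(\tau)=\max_z\bigl(2z(2-3\tau)-z^2\Gamma(\tau)\bigr)$, so the line is tangent to $S$ at $t$.

\paragraph{Type II ($1/m\le t<1/2$).}
The set $K$ spans a balanced complete $m$-partite graph and has no edges to $C$. Give weight $0$ to the $BC$ edges and $1/3$ to all others. Then $\omega=bc$, and the line is $(1-2b)^2+4(1-\tau)ab-2\tau(1-1/m)a^2$. Take
\[
a=\frac{1-t}{\Delta(t)},\qquad b=\frac{t(1-1/m)}{\Delta(t)},\qquad c=\frac{t(t-1/m)}{\Delta(t)} .
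\]
At $\tau=t$, the expression for the line is stationary in $(a,b)$ and equals $S(t)$. So this line is also tangent to $S$ at $t$. For $t=1/m$ we get the Tur\'an graph, with $(e,\nu)=(e_M,e_M/3)$. Using $t=1/m$ in the definition of $f$ therefore gives
\begin{equation}\label{eq:ethird}
f(e)\le e/3\qquad(e\le e_M).
\end{equation}

\begin{lemma}\label{lem:active}
Let $1/4<e\le e_M$.
\begin{enumerate}
\item[(i)] The pair $(e,f(e))$ is realized by a construction of Type I or II, or by a complete $4$-partite graph.
\item[(ii)] If some $t\ge1/3$ is active for $e$, then $e-3f(e)\ge0.03(1-3/m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma,\omega,\rho$ belong to the pair $(e,f(e))$, and let $t$ be active. The left derivative of $S$ at $1/2$ exceeds $-5S(1/2)$. So $t=1/2$ would give $\sigma(2/3)>0=S(2/3)$, which is impossible.

\emph{Suppose $t<1/2$.} If $t>1/m$, then $\sigma$ is the tangent at $t$, which is the line of Type~II. If $t=1/m$, its slope is at most that of the tangent. Evaluating both lines at $1$ gives $e\ge e_M$, so again they coincide. This proves (i). The quantity $bc=(1-1/m)(t-1/m)(t/\Delta(t))^2$ increases with $t$. For $t\ge1/3$ we thus get
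\[
\omega\ge\frac{3(1-1/m)(1-3/m)}{(10-6/m)^2}\ge0.03(1-3/m).
\]

\emph{Suppose $t>1/2$ and $M=5$.} Since $S$ is linear on this range, $\sigma(2/3)=0$, that is, $f(e)=e-1/4$. Then $4e-1=\sigma(1/3)\le8/17$. Hence $e<3/8$ and $\omega=3/4-2e\ge1/68$, which gives (ii). For (i), take the complete $4$-partite graph with parts $z,z,\frac12-z,\frac12-z$, where $2z(\frac12-z)=e-\frac14$. Group the parts into two halves and give weight $1$ to the edges inside the halves.

\emph{Suppose $t>1/2$ and $M\ge6$.} As $S$ has a double zero at $2/3$, the value $t=2/3$ would force $e\le1/4$. So $t<2/3$ and $\sigma$ is the line of Type~I, proving (i). By \eqref{eq:lineI},
\[
\alpha\ge\sigma(1/3)\ge2a-a^2\Bigl(\frac{25}{12}-\frac2{3q}\Bigr).
\]
The right side is concave in $a$. It exceeds $0.439+0.077/q$ at $a=0.34$ and exceeds $0.479$ at $a=1/2$. Both values exceed $\alpha$ for $q\ge4$. Hence $a<0.34$, and
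\[
\rho=\frac{(1-a)^2+a^2(1-t)^2}2+\frac{a^2}q\ge\frac{(1-a)^2}2+\frac{a^2}{18}+\frac{a^2}q\ge0.22+\frac{0.11}q .
\]
Now \eqref{eq:third} gives $4\omega\ge\rho-0.1-0.36/q\ge0.12-0.25/q\ge0.12-0.36/m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and (c)]
All the constructions are $M$-colorable. One of density $e_M$ must be balanced complete $M$-partite, and so has a fractional triangle decomposition. With \eqref{eq:ethird}, this gives $f(e_M)=e_M/3$.

For (b), take a large constant $C_M$ and round the class sizes in the construction of density $E/n^2+C_M/n$. If this density exceeds $e_M$, take the Tur\'an graph instead. Then delete the surplus edges.

For (c), note that $f$ is concave and $f(1/4)=0$. Its right derivative at $1/4$ is $1$, because only $t=2/3$ is active there. The bound \eqref{eq:HM} is the chord of $f$ over $[1/4,e_M]$ and has slope less than $1$. So $f$ lies strictly above it in the interior.
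\end{proof}

\section{A minimal counterexample}\label{sec:min}

The rest of the paper proves Theorem~\ref{thm:main}(a). Since $S_M\ge S_\infty$ and hence $f_M\ge f_\infty$ for $M\ge6$, it suffices to treat finite $M$. Suppose that an $n$-vertex graph violates (a).

A \emph{configuration} consists of a $K_{M+1}$-free graph $H$ on at most $n$ vertices, a probability vector $x$ on $V(H)$, edge capacities $k_{ij}\in[0,1]$, and a cover $w$ of $H$ with values in $[0,1]$. Put
\[
e=\sum_{ij\in E(H)}k_{ij}x_ix_j,\qquad \nu=\sum_{ij\in E(H)}k_{ij}w_{ij}x_ix_j .
\]
By compactness, $\nu-f(e)$ attains a minimum, which is negative. Choose a minimizer with the fewest vertices, and delete its edges of capacity $0$. All $x_i$ are positive. We write $x(X)=\sum_{i\in X}x_i$.

Let $\omega$, $\rho$ and $\sigma(\cdot)$ belong to $(e,\nu)$. Then
\begin{equation}\label{eq:below}
\sigma(\tau)<S(\tau)\qquad(1/m\le\tau\le2/3).
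\end{equation}
Taking $\tau=2/3$ gives $\nu<e-1/4$, so $e>1/4$. By the Motzkin--Straus theorem~\cite{MS}, $e\le e_M$. Hence $\omega>0$ by \eqref{eq:ethird}.

\paragraph{First-order conditions.}
Fix $H$ and $w$, and vary $(x,k)$. In each feasible direction, the derivative of $\nu-f(e)$ is nonnegative. It equals $\max_\lambda(\dot\nu-\lambda\dot e)$, where $\lambda$ ranges over the convex hull of the slopes $1/(3(1-t'))$ with $t'$ active for $e$. By the minimax theorem, a single such $\lambda$ satisfies $\dot\nu-\lambda\dot e\ge0$ in all feasible directions. Write $\lambda=1/(3(1-t))$. Then $1/m\le t\le2/3$, and some $t'\ge t$ is active.

Define a symmetric matrix by $D_{ij}=1-w_{ij}/\lambda$ on edges, and $D_{ij}=0$ on non-edges and on the diagonal. The cover condition becomes
\begin{equation}\label{eq:tri}
D_{ij}+D_{il}+D_{jl}\le3t\quad\text{for every triangle }ijl .
\end{equation}
A triangle is \emph{tight} if equality holds. Varying $k_{ij}$ shows that $0\le D_{ij}\le1$, and that $D_{ij}=0$ if $k_{ij}<1$. Thus $e-\nu/\lambda=\frac12x^{\mathsf T}Dx$. Varying $x$ gives the \emph{row equations}
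\begin{equation}\label{eq:row}
\sum_jD_{ij}x_j=\mu\quad\text{for all }i,\qquad\text{where }\ \sigma:=\sigma(t)=1-2\mu .
\end{equation}

Some edge $uv$ has $w_{uv}=0$, that is, $D_{uv}=1$. Otherwise, since $\omega>0$, the weights $\min\{1,w+\eta(w-1/3)\}$ would be a cheaper cover for small $\eta>0$. Let $N$ be the set of common neighbors of $u$ and $v$, and put
\[
a=x(N),\quad b=x_u,\quad c=x_v,\quad \eps=2-3t,\quad s_i=1-D_{ui}-D_{vi}.
\]
Then
\begin{equation}\label{eq:s}
s_i\ge0,\qquad s_u=s_v=0,\qquad s_i\ge\eps\ \ (i\in N),\qquad \sum_ix_is_i=\sigma .
\end{equation}
So $\sigma\ge0$, and \eqref{eq:below} gives $t<2/3$. If $\sigma=0$, then $N=\emptyset$ and every vertex is joined to $u$ or $v$ by an edge with $D=1$. By \eqref{eq:tri}, $H$ is then bipartite, contrary to $e>1/4$. Hence $\sigma>0$.

Put $A=\sigma/\eps$. The function
\begin{equation}\label{eq:mono}
\frac{\sigma(\tau)}{2-3\tau}=4\nu+\frac{\sigma(2/3)}{2-3\tau}\qquad(\tau<2/3)
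\end{equation}
is decreasing and less than $4\nu$. We obtain
\begin{equation}\label{eq:A}
A<4e-1,\qquad A<1/2,\qquad \mu>3t/4 .
\end{equation}
Here the last two inequalities are equivalent. They follow from the first if $e\le3/8$, and from $\mu=2et+2\omega(1-t)$ otherwise.

\section{The structure of the counterexample}\label{sec:str}

Let $d_i=\sum_{j\sim i}k_{ij}x_j$, so that $d$ is the gradient of $e$ with respect to $x$. Write $\ip h{h'}=h^{\mathsf T}Dh'$, and call a vector \emph{balanced} if its coordinates sum to zero. By \eqref{eq:row}, replacing $x$ by $x+h$ with $h$ balanced changes $e-\nu/\lambda$ by $\frac12\ip hh$. By minimality, no configuration has the same $e$ and a larger value of $e-\nu/\lambda$.

Let $\delta_i$ be the standard basis vectors, and let $h_{ij}=x-(\delta_i+\delta_j)/2$. For every balanced $h$,
\begin{equation}\label{eq:h}
\ip{h_{ij}}{h_{ij}}=\frac{D_{ij}}2-\mu,\qquad d\cdot h_{ij}=2e-\frac{d_i+d_j}2,\qquad \ip h{h_{uv}}=\frac{s\cdot h}2 .
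\end{equation}
In particular $\ip{h_{uv}}{h_{uv}}=\sigma/2>0$. Also $d\cdot h_{uv}>0$, because $d_u+d_v\le1+a\le1+A<4e$.

\begin{lemma}\label{lem:witness}
Every edge has $D_{ij}>0$, and hence $k_{ij}=1$. If $ij$ is a non-edge and $H+ij$ is $K_{M+1}$-free, then $ij$ has a \emph{witness}: a common neighbor $l$ with $D_{il}+D_{jl}>3t$.
\end{lemma}

\begin{proof}
A non-edge violating the second statement can be added with $w_{ij}=\lambda$ and capacity $0$. So if either statement fails, there is an edge with $D_{ij}=0$. Its capacity can move in at least one direction without changing $e-\nu/\lambda$. Replace $x$ by $x\pm\eta h_{uv}$, with $\eta$ small and the sign chosen so that this capacity can restore the value of $e$. This increases $e-\nu/\lambda$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sign}
Let $h,h'$ be balanced. If $d\cdot h=0$, then $\ip hh\le0$. If $d\cdot h$ and $d\cdot h'$ are positive and $\ip hh,\ip{h'}{h'}\ge0$, then
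\[
\ip h{h'}\ge\sqrt{\ip hh\ip{h'}{h'}}\qquad\text{and}\qquad s\cdot h>0 .
\]
\end{lemma}

\begin{proof}
Suppose $d\cdot h=0$ and $\ip hh>0$. Choose $\eta>0$ so that the form is positive at $h+\theta h_{uv}$ for all $|\theta|\le\eta$. For small $\zeta>0$, replacing $x$ by $x+\zeta(h+\theta h_{uv})$ lowers $e$ when $\theta=-\eta$ and raises it when $\theta=\eta$. Some intermediate $\theta$ preserves $e$ and increases $e-\nu/\lambda$, a contradiction.

For the second part, scale so that $d\cdot h=d\cdot h'$. The first part, applied to $h-h'$, gives $2\ip h{h'}\ge\ip hh+\ip{h'}{h'}$. This implies the first inequality. Taking $h'$ proportional to $h_{uv}$ and using \eqref{eq:h} gives the second.
\end{proof}

Suppose that a nonzero balanced $h$ is supported on an independent set and has $d\cdot h=0$. Moving $x$ along $h$ preserves $e$ and $\nu$ and eventually removes a vertex, which is impossible. So $H$ has no independent set of size three, and distinct non-adjacent vertices have distinct values of $d$. For a non-edge $ij$, write $i\to j$ if $d_i<d_j$, and call $i$ its \emph{tail} and $j$ its \emph{head}. Lemma~\ref{lem:sign}, applied to $\delta_j-\delta_i$ and $\delta_{j'}-\delta_{i'}$, gives
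\begin{equation}\label{eq:arcs}
s_i<s_j\quad\text{and}\quad D_{ii'}+D_{jj'}\ge D_{ij'}+D_{i'j}\qquad\text{whenever } i\to j,\ i'\to j' .
\end{equation}
If $j=i'$, this forces $D_{ij'}=0$ and gives an independent triple. So no vertex is both a head and a tail. A vertex outside $\{u,v\}\cup N$ is non-adjacent to $u$ or $v$, and so is a head by \eqref{eq:s} and \eqref{eq:arcs}. Therefore
\begin{equation}\label{eq:tails}
\text{every tail lies in }\{u,v\}\cup N,\qquad\text{and }s_i>0\text{ for all }i\ne u,v .
\end{equation}

\begin{lemma}\label{lem:heavy}
\begin{enumerate}
\item[(i)] If $D_{ij}>2\mu$, then $s_i+s_j<\eps$.
\item[(ii)] The edge $uv$ is the only edge with $w=0$.
\item[(iii)] If $z\in N$, then $D_{zl}\le3t-2\mu<3t/2$ for all $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $D_{ij}>2\mu$ implies $d\cdot h_{ij}>0$. If not, choose an exception $ij$ with $\beta=D_{ij}$ largest. Suppose $D_{il}>\beta$ for some $l$. Then $d\cdot h_{il}>0$, so some convex combination $h$ of $h_{ij}$ and $h_{il}$ has $d\cdot h=0$. But $\ip hh\ge\beta/2-\mu>0$, contrary to Lemma~\ref{lem:sign}. Thus all entries in row $i$, and likewise in row $j$, are at most $\beta$.

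The common neighbors of $i$ and $j$ have mass $\gamma\ge d_i+d_j-1\ge4e-1>A$. Adding rows $i$ and $j$ gives
\[
2\mu\le(1-\gamma)\beta+\gamma(3t-\beta).
\]
If $\gamma\le1/2$, the right side is at most its value $1-\eps\gamma$ at $\beta=1$, which gives $A\ge\gamma$. If $\gamma>1/2$, it is at most $3t/2$, since $\beta>2\mu>3t/2$. Both cases are contradictions.

Now Lemma~\ref{lem:sign} gives $0<s\cdot h_{ij}=\sigma-(s_i+s_j)/2$, and (i) follows from $2\sigma<\eps$. If $D_{ij}=1$, the same lemma gives $\ip{h_{ij}}{h_{uv}}\ge\sigma/2$. Then $s_i=s_j=0$ by \eqref{eq:h}, and (ii) follows from \eqref{eq:tails}.

For (iii), suppose $D_{zl}>3t-2\mu$. The numbers $D_{zi}+D_{li}$ have $x$-average $2\mu$, and they are less than $2\mu$ when $i$ is a common neighbor of $z$ and $l$. They are also less than $2\mu$ for $i\in\{u,v\}\setminus\{l\}$: such an $i$ is either a common neighbor or gives the value $D_{zi}\le3t-1<2\mu$. So some $i$, not a common neighbor, gives a value above $2\mu$. Since $s_z\ge\eps$, part (i) shows that $D_{li}>2\mu$ and $s_i<\eps\le s_z$. Hence $i\to z$. But $i\notin N$ because $s_i<\eps$, and $i\ne u,v$ because $i\not\sim z$. This contradicts \eqref{eq:tails}.
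\end{proof}

Let $R=V(H)\setminus\{u,v\}$. Let $P$ be the set of vertices of $R$ adjacent to $u$ but not to $v$, and $Q$ the set of those adjacent to $v$ but not to $u$.

\begin{lemma}\label{lem:structure}
\begin{enumerate}
\item[(i)] The set $R$ is a clique.
\item[(ii)] If $N\ne\emptyset$, then $t>1/3$ and $R=N\cup P\cup Q$.
\item[(iii)] Suppose $R=N\cup P\cup Q$ and $P\ne\emptyset$. Then $|P|\ge2$, each non-edge $vp$ has a witness in $\{u\}\cup Q$, and $D_{pp'}\le s_p$ for all $p,p'\in P$. The symmetric statement holds for $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tails and heads form a bipartition of the non-edges. By K\H{o}nig's theorem, the complement of a bipartite graph has chromatic number equal to its clique number. So we may fix a proper $M$-coloring of $H$. Its classes have size at most two.

(i) Suppose $z\to j$ with $z\in N$. Then $s_j>\eps$, so Lemma~\ref{lem:heavy} gives $D_{jl}\le2\mu$ and $D_{zl}\le3t-2\mu$ for all $l$. Thus $zj$ has no witness, and by Lemma~\ref{lem:witness} the vertices $z,j$ have the same color. This applies to every non-neighbor of $z$, so $j$ is the only one. Then $d_z=1-x_z-x_j\ge d_j$, a contradiction. By \eqref{eq:tails}, every tail is $u$ or $v$.

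(ii) A triangle on $uv$ gives $3t>1$. Suppose $z\in R$ is adjacent to neither $u$ nor $v$. By symmetry, assume that $z$ and $v$ have different colors. Then $vz$ has a witness $l$, and $l\in Q$ by Lemma~\ref{lem:heavy}(iii). A clique of $H+uz$ containing $uz$ avoids $v$ and $l$, so it has at most $|R|\le M$ vertices. Hence $uz$ also has a witness $l'$, which lies in $P$. By \eqref{eq:arcs}, $D_{ll'}\ge D_{vl}+D_{ul'}-1$. Therefore $D_{zl}+D_{zl'}+D_{ll'}>6t-1>3t$, contrary to \eqref{eq:tri}.

(iii) If $P=\{p\}$, then $d_v\ge d_p$, contrary to $v\to p$. Let $p,p'\in P$ be distinct. In a clique of $H+vp'$ containing $v$, we may replace $v$ by $p$ and obtain a clique of $H$. So $vp'$ has a witness $l$, and $l\in\{u\}\cup Q$ by Lemma~\ref{lem:heavy}(iii). Then
\[
D_{pp'}\le3t-D_{p'l}-D_{pl}<D_{vl}-D_{pl}\le1-D_{up}=s_p .
\]
The last inequality is an equality for $l=u$, and follows from \eqref{eq:arcs} for $l\in Q$.
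\end{proof}

The cover $w$ is optimal for the edge costs $x_ix_j$. Let $\phi$ be an optimal solution of the dual program, a fractional triangle packing with edge capacities $x_ix_j$. By complementary slackness and Lemma~\ref{lem:heavy}(ii),
\begin{equation}\label{eq:cs}
\begin{gathered}
\phi\text{ uses only tight triangles, saturates every edge other than }uv,\\
\text{and leaves capacity }e-3\nu=\omega\text{ unused on }uv .
\end{gathered}
\end{equation}
Replacing $w$ by another optimal cover gives another minimizer with the fewest vertices. Everything above then applies to the new cover, with its own $t$ and $D$.

\section{The cases $N=\emptyset$ and $N=R$}

\begin{lemma}\label{lem:standard}
It is impossible that $R=N\cup P$, $P\ne\emptyset$ and $\omega=c(b-a)$.
\end{lemma}

\begin{proof}
Give weight $0$ to $uv$, weight $2/3$ to the edges from $v$ to $N$, and weight $1/3$ to all other edges. This cover has cost $(e-bc+ac)/3=\nu$, so we may take it as $w$. The corresponding entries of $D$ are $1$, $2t-1$ and $t$. By Lemma~\ref{lem:structure}(iii), $u$ is a witness for the non-edges at $v$. So $1+t>3t$, that is, $t<1/2$. As $D$ is positive on edges, $N=\emptyset$.

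Now $|P|\le m$, $b=\mu$ and $\sigma=(1-t)x(P)$. Averaging the rows of $P$ gives $\mu\le tb+t(1-1/m)x(P)$. Hence
\[
\frac1\sigma=1+\frac{2\mu}\sigma\le1+\frac{2t(1-1/m)}{(1-t)^2}=\frac1{S(t)},
\]
contrary to \eqref{eq:below}.
\end{proof}

\begin{lemma}\label{lem:N}
$N\ne\emptyset$.
\end{lemma}

\begin{proof}
Otherwise $\omega=bc$ by \eqref{eq:cs}. Assume $b\ge c$, and suppose $u$ has a non-neighbor $z$. Delete $z$ and add its mass to $u$. Join $u$ to all remaining vertices, and join $v$ only to $u$. Give $uv$ weight $0$ and all other edges weight $1/3$. The new graph is $K_{M+1}$-free, since $|R|\le M$.

Each vertex of $R$ missed $u$ or $v$, and $b\ge c$, so $e$ does not decrease. Meanwhile $\omega$ increases to $(b+x_z)c$. All slopes of $f$ are at least $1/3$, so $\nu-f(e)=e/3-f(e)-\omega/3$ decreases, a contradiction. Hence $R=P$, which is nonempty because $e>1/4$. This contradicts Lemma~\ref{lem:standard}.
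\end{proof}

Suppose that a probability vector $y$ on a clique satisfies $\sum_jD_{ij}y_j=\mu'$ for all $i$ in the clique. Adding rows $i$ and $j$ and using \eqref{eq:tri} gives $2\mu'\le D_{ij}(y_i+y_j)+(3t-D_{ij})(1-y_i-y_j)$. Equivalently,
\begin{equation}\label{eq:pair}
4\mu'-3t\le(3t-2D_{ij})(1-2y_i-2y_j).
\end{equation}
The next lemma also follows from \eqref{eq:HM}. We give a direct proof using the pair weights of Durbin's sampling design~\cite{Du}.

\begin{lemma}\label{lem:jung}
If $q\ge4$, then $y^{\mathsf T}Dy\le t(1-1/q)$ for every probability vector $y$ on $N$.
\end{lemma}

\begin{proof}
Take a maximizer $y$, with value $\mu'$, and restrict to its support, of size $p\le|N|\le q$. There $Dy=\mu'\mathbf1$. Suppose $\mu'>t(1-1/q)\ge3t/4$. By \eqref{eq:pair} and Lemma~\ref{lem:heavy}(iii), $y_i+y_j<1/2$ for all $i\ne j$, so $p\ge5$.

Put $T_i=\sum_jD_{ij}$ and $W=\sum_iy_i/(1-2y_i)$. Then $\sum_iy_iT_i=p\mu'$, and $W\ge p/(p-2)$ by convexity. Summing \eqref{eq:tri} over the triangles on $ij$ gives $(p-4)D_{ij}+T_i+T_j\le3t(p-2)$. Multiply by $y_iy_j/(1-2y_i)$ and sum over ordered pairs $i\ne j$. The coefficient of $T_i$ is $y_i(1+W)$, so
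\[
(p-4)W\mu'+(1+W)p\mu'\le\tfrac32t(p-2)(1+W).
\]
Since $W/(1+W)\ge p/(2p-2)$, this gives $\mu'\le t(1-1/p)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:complete}
The graph $H$ is not complete.
\end{lemma}

\begin{proof}
Suppose it is. Take $w$ to be an optimal vertex of the polyhedron of covers. Only one coordinate of $w$ vanishes, so there are $|E(H)|-1$ linearly independent tight triangle constraints. This excludes $K_3$ and $K_4$. For $K_5$, take nine such triangles and let $T$ be the tenth. The vector $1-3w$ sums to zero on the nine triangles. It is therefore a multiple of the vector equal to $1$ on the six edges leaving $T$ and to $-2$ on the other four. So $w$ takes each of its values at least four times, a contradiction. Thus $q\ge|N|\ge4$.

Define the averages
\[
\xi=\frac1a\sum_{i\in N}x_iD_{ui},\qquad \eta=\frac1a\sum_{i\in N}x_iD_{vi},\qquad \bar D=\frac1{a^2}\sum_{i,j\in N}x_ix_jD_{ij},
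\]
and assume $\xi\ge\eta$. Put $\bar s=1-\xi-\eta\ge\eps$, so that $\sigma=a\bar s$. The row equations give $b=\mu-\eta a$, $c=\mu-\xi a$ and $\mu=\xi b+\eta c+\bar Da$. With Lemma~\ref{lem:jung}, we get
\begin{equation}\label{eq:ratio}
\frac\mu\sigma=\frac{\bar D-2\xi\eta}{\bar s^2}\le\frac{t(1-1/q)-2\xi\eta}{\bar s^2}.
\end{equation}
We show that $1/\sigma=1+2\mu/\sigma\le1/S(t)$, contrary to \eqref{eq:below}.

If $t\le1/2$, this follows from \eqref{eq:ratio} and $\bar s\ge\eps\ge1-t$.

If $t>1/2$ and $\xi\le t$, then $(t-\xi)(t-\eta)\ge0$ gives $\xi\eta\ge t(1-t-\bar s)$. So $\mu/\sigma\le t(2t-1-1/q+2\bar s)/\bar s^2$. This decreases for $\bar s\ge\eps$, because $2t-1-1/q+\eps=1-t-1/q>0$. Its value at $\bar s=\eps$ gives $1/\sigma\le\Gamma(t)/\eps^2$.

Finally let $t>1/2$ and $\xi>t$. For $i\in N$, \eqref{eq:pair} and Lemma~\ref{lem:heavy}(iii) give
\[
3t-2D_{ui}\ge\frac{\eps-2\sigma}{1-2b-2x_i},
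\]
with positive numerator and denominator. Multiply by $x_i$, sum over $N$, and use the convexity of $z\mapsto z/(1-2b-2z)$ together with $|N|\le q$. This gives $\eps-2\sigma\le(3t-2\xi)(1-2b-2a/q)$, where both factors are positive. Since $1-2b=a(2-2\xi-\bar s)$,
\[
\frac\eps\sigma-2\le\frac{(3t-2\xi)(2-2\xi-\bar s-2/q)}{\bar s}\le\frac{t(t-2/q)}\eps .
\]
Again $1/\sigma\le\Gamma(t)/\eps^2$.
\end{proof}

\section{The remaining cases}

By Lemmas~\ref{lem:structure}, \ref{lem:N} and~\ref{lem:complete} and symmetry, we may now assume that $R=N\cup P\cup Q$ with $N$ and $P$ nonempty, and that $t>1/3$. Some $t'\ge t$ is active for $e$. So Lemma~\ref{lem:active}(ii), \eqref{eq:below} and \eqref{eq:mono} give
\begin{equation}\label{eq:facts}
\omega\ge0.03(1-3/m),\qquad A<\sigma(1/3)<\alpha .
\end{equation}
The number $\rho=1-2e$ is the total mass of the ordered non-adjacent pairs, including the diagonal. We show that it is too large. Write $z_+=\max\{z,0\}$.

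\begin{lemma}\label{lem:budget}
Let $j=|P|\le M-3$ and $\kappa=1-1/j$. There is $L>0$ with $\eps L\le\sum_{p\in P}x_ps_p$ such that, with $c^*=c+x(P)-L$,
\[
c^2+2c\,x(P)+\sum_{p\in P}x_p^2\ \ge\ (c^*)^2+\frac{L^2}j+\frac{2\omega}\kappa-\kappa\Bigl(L-\frac\alpha2\Bigr)_+^2 .
\]
The symmetric statement holds for $Q$ if $Q$ is nonempty.
\end{lemma}

\begin{proof}
Put $z=\omega/c$ and fix $p\in P$. If $\phi(vil)>0$, then $vil$ is tight and $pil$ is a triangle, so $D_{pi}+D_{pl}\le D_{vi}+D_{vl}$. Multiply by $\phi(vil)/c$ and sum. By \eqref{eq:cs}, a neighbor $i\ne u$ of $v$ receives coefficient $x_i$, and $u$ receives $b-z$. Hence $\sum_{i\sim v}x_iD_{pi}\le\mu-s_pz$, and row $p$ gives
\begin{equation}\label{eq:link}
\sum_{p'\in P\setminus\{p\}}x_{p'}D_{pp'}\ge s_pz .
\end{equation}

Let $\theta_p=\min\{1,s_p/\eps\}$, $\ell_p=\theta_px_p$, $r_p=x_p-\ell_p$ and $L=\sum_p\ell_p$. For $p\ne p'$, the triangle $upp'$ and Lemma~\ref{lem:structure}(iii) give $D_{pp'}\le\min\{s_p+s_{p'}-\eps,\,s_p,\,s_{p'}\}$. Checking separately the case $s_p,s_{p'}\le\eps$, the case $s_{p'}>\eps$, and the case $s_p>\eps\ge s_{p'}$, we obtain
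\[
\theta_pD_{pp'}/s_p\le\theta_p+\theta_{p'}-1=\theta_p\theta_{p'}-(1-\theta_p)(1-\theta_{p'}).
\]
Multiply \eqref{eq:link} by $\ell_p/s_p$ and sum over $p$. With sums over ordered pairs,
\[
Lz\le\sum_{p\ne p'}\ell_p\ell_{p'}-\sum_{p\ne p'}r_pr_{p'}\le\kappa L^2-\sum_{p\ne p'}r_pr_{p'} .
\]
In particular $z\le\kappa L$. As $x_p^2\ge\ell_p^2+r_p^2$ and $c^*=c+\sum_pr_p$, the left side of the lemma is at least
\[
(c^*)^2-\sum_{p\ne p'}r_pr_{p'}+2cL+\frac{L^2}j\ \ge\ (c^*)^2+\frac{L^2}j+Y,\qquad Y:=2cL+Lz-\kappa L^2 .
\]
If $\kappa L\le2c$, then $Y=2\omega/\kappa+(\kappa L-z)(2c/\kappa-L)\ge2\omega/\kappa$. Otherwise $\kappa L\ge\sqrt{2cz}=\sqrt{2\omega}$, and
\[
Y\ge2L\sqrt{2\omega}-\kappa L^2=\frac{2\omega}\kappa-\kappa\Bigl(L-\frac{\sqrt{2\omega}}\kappa\Bigr)^2 .
\]
It remains to check that $\sqrt{2\omega}/\kappa\ge\alpha/2$. By \eqref{eq:facts} and $j\le m-2$,
\[
\frac{8\omega}{\kappa^2}\ge0.24\,\frac{(m-2)^2}{m(m-3)} .
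\]
For $m=4$, the right side is $0.24>(8/17)^2=\alpha^2$. For $m\ge5$, it is at least $0.24\cdot\frac89>(5/11)^2\ge\alpha^2$, because $9(m-2)^2-8m(m-3)=(m-6)^2$.
\end{proof}

\subsection*{The case $Q\ne\emptyset$}

Put $j=|P|$ and $j'=|Q|$. Then $j,j'\ge2$ and $j+j'+|N|\le M$, so Lemma~\ref{lem:budget} applies to both sets. It gives $L,c^*$ for $P$ and $L',b^*$ for $Q$. By symmetry assume $L\ge L'$. Put $A'=a+L+L'$. By \eqref{eq:s} and \eqref{eq:facts}, $A'\le A<\alpha$, so $L'<\alpha/2$. Also $b^*+c^*=1-A'$ and $\frac1{j-1}+\frac1{j'-1}\ge\frac4{m-2}$. Adding the two estimates and $\sum_{i\in N}x_i^2$, and using Cauchy--Schwarz, we get
\[
\rho-4\omega\ge\frac{(1-A')^2}2+\frac{L^2}j+\frac{(A'-L)^2}{M-j}+\frac{8\omega}{m-2}-\kappa\Bigl(L-\frac\alpha2\Bigr)_+^2 .
\]
Here
\[
\frac{L^2}j+\frac{(A'-L)^2}{M-j}\ge\frac{A'^2}M+\frac4M\Bigl(L-\frac{jA'}M\Bigr)^2 .
\]
If $M\le6$, then $j\le M/2$ and $\kappa\le2/3\le4/M$, so the last square absorbs the negative term. In that case put $U=0$. If $M\ge7$, the negative term is at least $-U$, where $U=(1-\frac1{m-2})\alpha^2/4$.

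The function $(1-A')^2/2+A'^2/M$ decreases on $[0,1/2]$, so we may replace $A'$ by $\alpha$. By \eqref{eq:third}, $\rho-4\omega<(3\alpha-1)/2$. Using $1-5\alpha/2=-3\alpha/(2m)$ and \eqref{eq:facts}, we conclude that
\[
\Phi:=\frac{\alpha^2}2-\frac{3\alpha}{2m}+\frac{\alpha^2}{m+1}+\frac{0.24(m-3)}{m(m-2)}-U<0 .
\]
But $\Phi>0.008$ for $m=4$ and $\Phi>0.03$ for $m=5$. For $m\ge6$ we have $m\alpha\ge8/3$, so
\[
m\Phi\ge\frac{m\alpha^2}4+\Bigl(\frac m{m+1}+\frac14\Bigr)\alpha^2-\frac{3\alpha}2+0.18\ge\alpha^2-\frac{5\alpha}6+0.18>0 .
\]
This is a contradiction.

\subsection*{The case $Q=\emptyset$}

Suppose that $\phi$ uses no triangle $vzz'$ with $z,z'\in N$. Then every edge $vz$ with $z\in N$ is saturated by the triangle $uvz$. So $\omega=c(b-a)$, contrary to Lemma~\ref{lem:standard}. Hence some triangle $vzz'$ with $z,z'\in N$ is tight. Put
\[
y=\frac{D_{vz}+D_{vz'}}2,\qquad g_i=\frac{D_{zi}+D_{z'i}}2 .
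\]
Then $D_{zz'}=3t-2y$ and $\sum_ix_ig_i=\mu$. By Lemma~\ref{lem:heavy}(iii) and the triangles on $uv$,
\[
3t/4<\mu\le y\le3t-1<3t/2 .
\]
We also have
\begin{equation}\label{eq:g}
g_i\le y\quad\text{for all }i,\qquad g_i+D_{vi}\le3t-y\quad\text{for }i\in\{u\}\cup N .
\end{equation}
For $i\ne z,z'$ these follow from the triangles $izz'$, $ivz$ and $ivz'$. For $i\in\{z,z'\}$ they follow from $g_i=3t/2-y$ and $D_{vi}<3t/2$.

The neighbors of $v$ have mass $a+b$. So \eqref{eq:g} gives $2\mu\le(a+b)(3t-y)+(1-a-b)y$. Since $y<3t/2<2\mu$, it follows that
\begin{equation}\label{eq:half}
a+b>1/2 .
\end{equation}
If $N=\{z,z'\}$, then $g_i\le3t/2-y$ for all neighbors $i$ of $v$. This gives $\mu\le(a+b)(3t/2-y)+(1-a-b)y\le3t/4$, which is false. Hence $|N|\ge3$. With $j=|P|\ge2$, the clique $\{u\}\cup N\cup P$ gives
\[
|N|+j\le m,\qquad j\le M-4,\qquad M\ge6,\qquad A<\alpha\le5/11 .
\]

\paragraph{A bound on $A$.}
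By \eqref{eq:g} and $b\le\mu<1/2$, we have $\mu\le b(3t-1-y)+(1-b)y\le(1-b)(1-\eps)$. Row $v$ gives $\mu\le b+(1-\eps)a\le b+(1-\eps)A$. Eliminating $b$ and substituting $2\mu=1-\eps A$ yields
\[
\eps\le A\bigl(1+(1-\eps)^2\bigr).
\]
As $A<5/11$ and $\eps<1$, this forces $\eps<0.56$, that is, $t>0.48$. Put
\[
S_1=S(2/5)=\frac{9m}{29m-20},\qquad S_2=S(3/5)=\frac{m-1}{19m-49}.
\]
By \eqref{eq:mono}, \eqref{eq:below} and the linearity of $\sigma(\cdot)$,
\begin{equation}\label{eq:Abound}
A<\frac{\sigma(0.48)}{0.56}<\frac{15S_1+10S_2}{14}\le0.371+\frac{0.385}m .
\end{equation}
For the last step, note that $S_1$ and $S_2$ are convex functions of $1/m\in[0,1/5]$. At the two endpoints, $(15S_1+10S_2)/14$ is less than $0.3702$ and $0.4479$, respectively.

\paragraph{A lower bound on $\rho$.}
Take $L$ and $c^*$ from Lemma~\ref{lem:budget}, and put $A'=a+L\le A$. Then $b+c^*=1-A'$, and \eqref{eq:half} gives $b-c^*>2L-A'$. Hence
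\[
b^2+(c^*)^2\ge\frac{(1-A')^2}2+2\Bigl(L-\frac\alpha2\Bigr)_+^2 .
\]
Also $L^2/j+\sum_{i\in N}x_i^2\ge A'^2/m$. Put $k=M-5\ge j-1$. Lemma~\ref{lem:budget} and \eqref{eq:Abound} give
\begin{equation}\label{eq:final}
\Psi:=\rho-2\omega\Bigl(1+\frac1k\Bigr)\ge\frac{(1-A')^2}2+\frac{A'^2}m\ge0.1978-\frac{0.1046}m+\frac{0.359}{m^2}>0.19 .
\end{equation}
The last inequality holds because $0.1046^2/(4\cdot0.359)<0.0077$.

\paragraph{The contradiction.}
If $k=1$, then \eqref{eq:third} gives $\Psi<(3\alpha-1)/2=2/11<0.19$. If $k\ge2$, then \eqref{eq:line} and \eqref{eq:below} give
\[
2k\Psi=(k+3)\sigma(2/5)+(k-2)\sigma(3/5)-1<(k+3)S_1+(k-2)S_2-1 .
\]
For $k=2,3,4$, the right side is less than $0.754$, $1.138$ and $1.514$, respectively. Each of these is less than $0.38k$. For $k\ge5$, use $m=k+4$ to get
\[
S_1\le\frac9{29}+\frac{180}{841(k+3)},\qquad S_2\le\frac1{19}+\frac{30}{361(k+1)},\qquad \frac{k-2}{k+1}\le\frac k{10}.
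\]
Then $2k\Psi<0.3713k+0.04<0.38k$. In every case $\Psi<0.19$, contrary to \eqref{eq:final}.

No minimal counterexample exists, and Theorem~\ref{thm:main}(a) follows. \qed

\end{document}
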